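\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Af}{\mathbf{A}_{f}}
\newcommand{\rA}{\mathcal{A}}
\newcommand{\rC}{\mathcal{C}}
\newcommand{\rD}{\mathcal{D}}
\newcommand{\rE}{\mathcal{E}}
\newcommand{\rF}{\mathcal{F}}
\newcommand{\rK}{\mathcal{K}}
\newcommand{\rO}{\mathcal{O}}
\newcommand{\rV}{\mathcal{V}}
\newcommand{\rX}{\mathcal{X}}
\newcommand{\rY}{\mathcal{Y}}
\newcommand{\inv}{\mathrm{inv}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\AJ}{AJ}
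\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\title[The generalized Franchetta conjecture with level structure]{The generalized Franchetta conjecture fails for some hyper-K\"ahler varieties with level structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
According to the generalized Franchetta conjecture, a cycle defined over a whole locally complete family of polarized hyper-K\"ahler varieties is determined, on each fiber, by its cohomology class. We prove, unconditionally, that this is false for moduli spaces with level structure. For every $n\geq 14$, infinitely many degrees and a suitable level, the universal $2n$-fold of generalized Kummer type carries algebraically trivial cycles which span a space of uncountable dimension in the Chow group of the generic fiber. The cycles are built from lines on the Fermat cubic fourfold, and they are detected by a purity theorem for the generic abelian fourfold of Weil type. The conjecture without level structure is not settled here.
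\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Franchetta's conjecture, now a theorem \cite{Harer}, says that the only line bundles which can be put on all curves of genus $g$ at once are the powers of the canonical bundle. O'Grady \cite{OG13} asked whether, likewise, the only $0$-cycles which can be put on all polarized K3 surfaces of genus $g$ are the multiples of the Beauville--Voisin class \cite{BV}. This is known for finitely many genera; see \cite{PSY}, \cite{FL}, \cite{Lu}. Our subject is the extension of O'Grady's question to higher dimension.

\begin{conj}[Generalized Franchetta conjecture {\cite[Conjecture 1.3]{FLV}}, \emph{cf.}~\cite{BL}]\label{conj:GFC}
Let $\rX\to\rF$ be the universal family over a moduli stack of polarized hyper-K\"ahler varieties. A cycle $z\in\CH^{*}(\rX)$ which is homologically trivial on the fibers is rationally trivial on the fibers.
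\end{conj}

The conjecture comes in two forms. The base is either the moduli stack itself or, as in \cite[\S3.4]{BL} and in the comment following \cite[Conjecture 1.3]{FLV}, the moduli stack with a level structure. A \emph{level $\ell$ structure} on $X$ is a trivialization of $H^{2}(X,\Z/\ell)$.

Fu, Laterveer and Vial proved Conjecture \ref{conj:GFC}, without level structure, for Fano varieties of lines on cubic fourfolds \cite{FLV} and for Lehn--Lehn--Sorger--van Straten eightfolds \cite{FLV2}. Their proofs rest on explicit unirational parameter spaces. The evidence which applies to all degrees and levels is the cohomological version for $0$-cycles, due to Bergeron and Li \cite[Theorem 8.1.1]{BL} when $b_{2}$ is large. Franchetta properties are now also used as hypotheses, for instance in \cite{MSY}. We know of no counterexample to either form in the literature.

The goal of this paper is to disprove the second form. We state this result first, and then the results on which it rests.

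\subsection{Varieties of generalized Kummer type}

\begin{thm}\label{thm:main}
Let $n\geq14$ and $d\geq 1$ be such that $3d(n+1)$ is a square. Let $\rF$ be a connected component of the moduli stack of $2n$-dimensional hyper-K\"ahler varieties of generalized Kummer type with a polarization of Beauville--Bogomolov degree $2d$. Then there is an integer $\ell\geq3$ with the following property. Let $\rF_{\ell}$ be a connected component of the stack of level $\ell$ structures over $\rF$, and let $\rX\to\rF_{\ell}$ be the universal family.
\begin{enumerate}[$(i)$]
\item There is a cycle $z\in\CH^{n}(\rX)$, algebraically equivalent to zero, whose restriction to a very general fiber is not rationally equivalent to zero.
\item The algebraically trivial cycles in $\CH^{n}(\rX)$ span a subspace of uncountable dimension in the Chow group of the geometric generic fiber.
\end{enumerate}
\end{thm}

The proof is given in \S\ref{sect:Kummer}. For each $n$ there are infinitely many admissible degrees, for instance $d=3(n+1)m^{2}$. The conclusion persists under any dominant base change. It therefore holds for every level divisible by $\ell$, and for any finer rigidification which turns the base into a scheme. Our cycles are homologically trivial on the total space $\rX$, so they are invisible to the cohomological version of the conjecture.

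\subsection{Abelian fourfolds of Weil type}

Let $\omega=e^{2\pi i/3}$ and $K=\Q(\omega)$. By O'Grady \cite{OG21} and Markman \cite{Markman}, the intermediate Jacobians of the varieties in Theorem \ref{thm:main} form a complete family of abelian fourfolds of Weil type for $K$. Let $\rA\to B$ be such a family (a \emph{Weil family}, see Definition \ref{def:Weil}). Its first cohomology with coefficients in $K$ splits as $W\oplus\overline{W}$, and we set $V=\Sym^{4}W$.

To show that a cycle survives on the generic fiber, one has to control what can be supported over an \emph{arbitrary} divisor of the base. This is the role of the next result, in which $B$ may be any open subset of any ramified cover of the Shimura variety.

\begin{thm}\label{thm:purity}
For any Weil family, $H^{1}(B,V\oplus\overline V)=0$, and the mixed Hodge structure $H^{2}(B,V\oplus\overline V)$ is pure of type $(6,0)+(0,6)$.
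\end{thm}

The proof, in \S\ref{sect:purity}, starts from the infinitesimal method of Green, Voisin and Nori \cite{Nori}. That method does not give vanishing here, but it represents the relevant classes by closed holomorphic forms. We show that these forms satisfy a differential equation which forbids poles and ramification along algebraic divisors.

\subsection{Fermat cubics}

Let $E_{0}$ be the Fermat cubic curve, and let $\psi\subset H^{1}(E_{0},K)$ be the line of type $(1,0)$. We write $\psi^{m}$ for $\psi^{\otimes m}\subset H^{m}(E_{0}^{m},K)$, and $\rV$ for the relative Chow motive over $B$ with realization $V$. Theorem \ref{thm:purity} leaves room for $\psi^{6}$ inside $H^{2}(B,V)$. We realize such an inclusion by an algebraic cycle.

\begin{thm}\label{thm:theta}
There are a Weil family over a base $B$, and a correspondence $\Theta$ of degree $0$ from $E_{0}^{6}$ to $\rV$, such that $\Theta_{*}\colon\psi^{6}\to H^{2}(B,V)$ is non-zero.
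\end{thm}

The correspondence is constructed in \S\ref{sect:lines}, by attaching three lines on the Fermat cubic fourfold to a curve of genus one with eight marked points. It will be applied to the following cycle, found in \S\ref{sect:AJ}.

\begin{thm}\label{thm:AJ}
There is a homologically trivial cycle $\zeta\in\CH^{3}(E_{0}^{5})_{K}$, defined over a number field $k$ and lying in the summand with realization $\psi^{5}$, whose $7$-adic Abel--Jacobi class in $H^{1}(k,\psi^{5}(3))$ is non-zero.
\end{thm}

The cycles of Theorem \ref{thm:main} are obtained from $\Theta_{*}(\zeta\times([t]-[0]))$, $t\in E_{0}(\C)$, by means of Markman's hyperholomorphic sheaves.

Several ideas are borrowed. The use of the residue theorem in \S\ref{sect:lines} is familiar from Witten's class on moduli of spin curves, \emph{cf.}~\cite{PV}. The relation between $E_{0}^{3}$ and the Hesse pencil is due to Schoen \cite{Schoen87}. The cycle $\zeta$ is in essence a generalized Heegner cycle \cite{BDP}, and we detect it with Ihara's theorem, as Cornut \cite{Cornut} did for Heegner points. Products of an arithmetic cycle with a transcendental point were studied by Rosenschon and Saito \cite{RS}.

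\begin{rmk}[What is not proven]
Theorem \ref{thm:main} falls short of disproving Conjecture \ref{conj:GFC} for the stack $\rF$ without level structure. The class given by Theorem \ref{thm:theta} is only shown to be invariant under a congruence subgroup. We prove nothing about O'Grady's question, or about other deformation types.
\end{rmk}

\noindent\textbf{Conventions.} Varieties are complex unless a field of definition is mentioned. Chow groups have rational coefficients, and a subscript $K$ means that coefficients are extended to $K\subset\C$. Correspondences may have coefficients in $K$. We fix an embedding $K\subset\Q_{7}$, and use the same symbol for the Betti and the $7$-adic realization of a motive.

\section{General remarks}

\subsection{Generic fiber and very general fibers}
Extension of the ground field is injective on Chow groups with rational coefficients. Hence a cycle which is non-zero on the generic fiber of a family stays so after a dominant base change, and is non-zero on a very general fiber. We also need a version with a parameter.

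\begin{lemma}\label{lemma:spread}
Let $\rY\to B$ be a smooth projective family over a smooth variety, let $T$ be a smooth projective curve, and let $Z\in\CH^{i}(T\times\rY)_{K}$. Assume that $Z_{t}$ vanishes on the generic fiber of $\rY\to B$ for uncountably many $t\in T$. Then, after shrinking $B$, the class $Z$ is supported over a divisor $B'\subset T\times B$ which is finite and \'etale over $B$.
\end{lemma}

\begin{proof}
All the data are defined over a countable algebraically closed field $k$. One of the given points $t$ is not defined over $k$, so it is a geometric generic point of $T_{k}$. Therefore $Z$ vanishes over the generic point of $T\times B$. We conclude by the localization sequence.
\end{proof}

\subsection{Abel--Jacobi classes}
Let $Y$ be a smooth variety over a finitely generated field $k\subset\C$. A homologically trivial cycle $z\in\CH^{i}(Y)_{K}$ has a class
\[\AJ(z)\in H^{1}\bigl(k,H^{2i-1}(Y_{\bar k},\Q_{7}(i))\bigr),\]
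defined by continuous \'etale cohomology \cite{Jannsen}. It is compatible with pull-back, proper push-forward and multiplication by cycles. A non-zero class stays non-zero over any finitely generated extension of $k$.

\subsection{Weil families}
Let $W_{0}$ be the hermitian space over $K$ which is the sum of two hyperbolic planes. Let $G=\SU(W_{0})$, and let $\rD$ be the $4$-dimensional domain of positive planes in $W_{0}\otimes_{K}\C$. For a neat arithmetic group $\Gamma\subset G(\Q)$, the smooth quasi-projective variety $\Gamma\backslash\rD$ carries a family of abelian fourfolds with an action of $K$, well defined up to isogeny. These are the fourfolds of Weil type of discriminant~$1$.

\begin{defi}\label{def:Weil}
A \emph{Weil family} $\rA\to B$ is the pull-back of this family under an \'etale morphism $B\to\Gamma\backslash\rD$, not necessarily finite, with $B$ a connected variety.
\end{defi}

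The monodromy group of a Weil family has finite index in $\Gamma$. We denote by $W$ the variation of Hodge structure of weight $1$, with coefficients in $K$, attached to $W_{0}$. Its Hodge bundles $S=W^{1,0}$ and $Q=W^{0,1}$ have rank $2$, and the Kodaira--Spencer map gives
\[\Omega^{1}_{B}\simeq S\otimes Q^{\vee}.\]
The Deninger--Murre projectors \cite{DM}, the action of $K$ and the permutations of the factors cut out of $\rA^{4/B}$ a relative motive $\rV$, whose realization is $V=\Sym^{4}W$ placed in degree $4$. We write $\CH^{i}(\rV)$ for the corresponding summand of $\CH^{i}(\rA^{4/B})_{K}$. The corresponding summand of $H^{i+4}(\rA^{4/B},K)$ is $H^{i}(B,V)$. In particular $H^{i}(B,V\oplus\overline V)$ carries a mixed Hodge structure with weights $\geq i+4$.

\section{Abelian fourfolds of Weil type}\label{sect:purity}

In this section we prove Theorem \ref{thm:purity}, and deduce from it a criterion for a cycle to survive on the generic fiber.

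\subsection{Removable singularities}
A covector on $\rD$ is an element of $S\otimes Q^{\vee}$, so it has a rank.

\begin{lemma}\label{lemma:rank2}
Let $H\subset\Gamma\backslash\rD$ be an irreducible algebraic divisor. At a general point, the conormal vectors of $H$ have rank $2$.
\end{lemma}

\begin{proof}
Suppose that they have rank $1$. Realize $\rD$ as the unit ball in the space of $2\times2$ matrices. A local lift of $H$ is then the graph of a solution of a first-order equation with constant coefficients. By the method of characteristics, it is a union of open pieces of affine lines.

By the Ax--Lindemann theorem \cite{KUY}, the Zariski closure of the image of such a piece is a weakly special subvariety. It has positive dimension and lies in $H$. As $G$ is almost simple, a weakly special subvariety through a Hodge generic point is either a point or all of $\Gamma\backslash\rD$ \cite{Moonen}. So a non-empty analytic open subset of $H$ is covered by the countably many proper special subvarieties. It follows that $H$ is special, hence totally geodesic.

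The tangent space of a totally geodesic complex submanifold is stable under the triple product $\{a,b,c\}=ab^{*}c+cb^{*}a$. In suitable orthonormal bases, the kernel of a covector of rank $1$ is the space of upper triangular matrices. It is not stable, because $\{e_{22},e_{12},e_{11}\}=e_{21}$.
\end{proof}

Filter the algebraic de Rham complex of $V$ by $F^{p}=(\Omega^{i}_{B}\otimes F^{p-i}V)_{i}$. Fiberwise, the graded complex computes the cohomology of the abelian Lie algebra $S^{\vee}\otimes Q\subset\mathfrak{sl}_{4}$ with values in $\Sym^{4}W$. The highest weight plus $\rho$ is $(7,2,1,0)$. By Kostant's theorem \cite{Kostant}, the cohomology has one irreducible constituent for each pair $\{a,b\}\subset\{7,2,1,0\}$, and it lies in $\mathrm{Gr}_{F}^{p}$ with $p=a+b-1$:
\begin{equation}\label{eq:Kostant}
\begin{array}{c|cccccc}
\text{degree}&0&1&2&2&3&4\\ \hline
p&0&1&2&6&7&8
\end{array}
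\end{equation}
The same table holds for $\overline V$, with the roles of $S$ and $Q^{\vee}$ exchanged.

\begin{prop}\label{prop:removable}
Let $\phi$ be an algebraic section of $\Omega^{2}_{B}\otimes F^{4}V$ such that $\nabla\phi=0$. Then $\phi$ is the pull-back of a holomorphic section $\phi_{\rD}$ defined on all of $\rD$ and invariant under the monodromy group of $B$. The same holds for $\overline V$.
\end{prop}

\begin{proof}
We have $F^{4}V=\Sym^{4}S$. Let $\Omega^{+}\simeq\Sym^{2}S\otimes\det Q^{\vee}$ be the summand of $\Omega^{2}$ spanned by the forms $\beta_{s}=(s\otimes q_{1})\wedge(s\otimes q_{2})$, where $s\in S$ and $q_{1},q_{2}$ is a basis of $Q^{\vee}$. The graded differential kills $\phi$. By \eqref{eq:Kostant}, its kernel on $\Omega^{2}\otimes\Sym^{4}S$ is irreducible. This kernel contains the elements $\beta_{s}\otimes s^{4}$. Hence $\phi$ is a section of $\Omega^{+}\otimes\Sym^{4}S$.

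The decomposable elements of $\Omega^{+}$ are the $\beta_{s}$, and these are divisible only by covectors of rank $1$. So the exterior product with a covector of rank $2$ is injective on $\Omega^{+}\otimes\Sym^{4}S$.

We may assume that $B$ is finite over the complement of a divisor $H$ in $\Gamma\backslash\rD$, and we view $\phi$ as a finitely-valued section there. Let $u$ be a local coordinate defining $H$ near a general point of one of its components. In a local frame of $\Omega^{+}\otimes\Sym^{4}S$, each branch of $\phi$ has a Puiseux expansion $\sum_{\gamma}u^{\gamma}\phi_{\gamma}$, with $\gamma\in\Q$ bounded below and $\phi_{\gamma}$ independent of $u$. Suppose that some exponent outside $\Z_{\geq0}$ occurs, and let $\gamma$ be the smallest one. The coefficient of $u^{\gamma-1}$ in $\nabla\phi$ is $\gamma\,du\wedge\phi_{\gamma}$. By Lemma \ref{lemma:rank2} it is non-zero, a contradiction.

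Thus every branch is holomorphic across the general points of $H$. A germ of $\phi$ can therefore be continued along every path in the complement of an analytic subset of codimension $\geq2$ in $\rD$. This complement is simply connected, so we get a single-valued section, which extends to $\rD$ by Hartogs' theorem. Its pull-back to the universal cover of $B$ agrees with $\phi$, whence the invariance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:purity}]
Write $H^{i}=H^{i}(B,V\oplus\overline V)\otimes_{K}\C$. The step $F^{p}H^{i}$ of the Hodge filtration is contained in the image of $\mathbb{H}^{i}(B,F^{p})$. By \eqref{eq:Kostant}, the inclusion $F^{6}\subset F^{3}$ is a quasi-isomorphism, and the complex $F^{6}$ starts in degree $2$ with $\Omega^{2}_{B}\otimes F^{4}$.

It follows that $F^{3}H^{1}=0$. By Hodge symmetry, every type $(p,q)$ occurring in $H^{1}$ has $p,q\leq2$. Since the weights are $\geq5$, we get $H^{1}=0$.

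It also follows that $F^{3}H^{2}=F^{6}H^{2}$ is spanned by classes of forms $\phi$ as in Proposition \ref{prop:removable}, provided we show that such a class has type $(6,0)$. Let $\Gamma'$ be the monodromy group of $B$. The class of $\phi$ comes from the class of $\phi_{\rD}$ on $\Gamma'\backslash\rD$. The Baily--Borel boundary of this fourfold has dimension $1$, so a general complete intersection surface $\Sigma\subset\Gamma'\backslash\rD$ is smooth and projective. Restriction to $\Sigma$ is injective on $H^{2}$, by the Lefschetz theorem for quasi-projective varieties \cite[II.1.2]{GM}. On $\Sigma$ the class of $\phi_{\rD}$ has type $(6,0)$ in a pure Hodge structure. By strictness, the class of $\phi$ lies in $F^{6}\cap W_{6}$.

So the only type $(p,q)$ in $H^{2}$ with $p\geq3$ is $(6,0)$, and by symmetry the only one with $q\geq3$ is $(0,6)$. There are no others, since $p+q\geq6$.
\end{proof}

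\subsection{Cycles on the generic fiber}
Let $\pi_{\psi}\in\CH^{1}(E_{0}\times E_{0})_{K}$ be the projector onto $\psi$. For $t\in E_{0}(\C)$, set $\langle t\rangle=\pi_{\psi*}[t]$. This cycle is algebraically trivial and depends additively on $t$.

\begin{prop}\label{prop:survive}
Let $\zeta$ be as in Theorem \ref{thm:AJ}. Consider any Weil family, and any correspondence $\Theta$ of degree $0$ from $E_{0}^{6}$ to $\rV$ which is non-zero on $\psi^{6}$. Let $\eta$ be the generic point of $B$. Then the homomorphism
\[E_{0}(\C)\to\CH^{4}(\rV_{\eta}),\qquad t\mapsto\Theta_{*}(\zeta\times\langle t\rangle)|_{\eta}\]
has countable kernel.
\end{prop}

\begin{proof}
Let $T$ be another copy of $E_{0}$, and let $Z=\Theta_{*}(\zeta\times\pi_{\psi})\in\CH^{4}(T\times\rV)$, so that $Z_{t}=\Theta_{*}(\zeta\times\langle t\rangle)$. Suppose that the kernel is uncountable. We may shrink $B$, since a non-zero class of type $(6,0)$ stays non-zero on a dense open subset. By Lemma \ref{lemma:spread}, $Z$ is then the push-forward of a cycle $Z'\in\CH^{3}(\rV_{B'})$, where $B'\subset T\times B$ is finite \'etale over $B$.

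Theorem \ref{thm:purity} applies to each component of $B'$. The class of $Z'$ in $H^{2}(B',V)$ has type $(3,3)$, so it vanishes. Choose a finitely generated field $k$ over which all the data are defined. Then $\AJ(Z')$ is defined, and it lies in $H^{1}(k,H^{1}(B',V)(3))=0$. Hence $\AJ(Z)=0$.

On the other hand, $\AJ(Z)$ is the image of $\AJ(\zeta)$ under the injection of Galois modules
\[\psi^{5}(3)\simeq\psi^{6}\otimes\overline\psi\,(4)\xrightarrow{\ \Theta_{*}\ }H^{2}(B,V)\otimes H^{1}(T)(4),\]
whose target is a direct summand of $H^{7}(T\times\rV)(4)$. By Theorem \ref{thm:purity} for $B$, the cokernel of this injection is pure of weight $-1$, so it has no Galois invariants. The induced map on $H^{1}(k,-)$ is therefore injective, and $\AJ(Z)\neq0$. This is a contradiction.
\end{proof}

\section{Lines on the Fermat cubic fourfold}\label{sect:lines}

In this section we prove Theorem \ref{thm:theta}, and we control the level of the resulting class.

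Let $Y=\{u_{1}^{3}+\dots+u_{6}^{3}=0\}\subset\PP^{5}$. Let $F$ be its Fano variety of lines and $\sigma$ the symplectic form of $F$. The incidence correspondence identifies $H^{3,1}(Y)$ with $\C\sigma$ \cite{BD}. We use two consequences of this.
\begin{itemize}
\item A linear map preserving the cubic form multiplies $\sigma$ by its determinant. This follows from Griffiths' description of $H^{3,1}(Y)$ by residues.
\item Some correspondence of degree $0$ from $E_{0}^{2}$ to $F$ maps $H^{2,0}(E_{0}^{2})$ onto $\C\sigma$. This follows from the inductive structure of Fermat varieties \cite{SK}.
\end{itemize}

Let $M_{k}$ be the moduli space of curves $E$ of genus one with $k$ distinct marked points and a symplectic level $3$ structure on the Jacobian. It is smooth and connected, of dimension $k$. If $D$ is the divisor of marked points and $dz$ is a non-zero regular $1$-form, the cotangent space is $H^{0}(E,\rO(D))\,dz^{2}$.

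\subsection{Six points on a curve of genus one}
Let $(E,y_{1},\dots,y_{6})\in M_{6}$ and $D=\sum y_{j}$. Choose a line bundle $L$ of degree $2$ and a section $h$ of $L^{3}$ with divisor $D$. For $s\in H^{0}(L)$ we have
\[\Res_{y_{j}}\frac{s^{3}\,dz}{h}=\frac{s(y_{j})^{3}}{h'(y_{j})}=u_{j}(s)^{3},\]
where $u_{j}$ is a linear form on $H^{0}(L)$, defined up to a cube root of unity. By the residue theorem, the image of $(u_{1},\dots,u_{6})$ is a line on $Y$. We obtain a multivalued map $\lambda$ from $M_{6}$ to $F$. It becomes single-valued on the \'etale cover which parameterizes the choices of $L$ and of the cube roots. This cover is a tower of $\Z/3$-torsors.

\begin{lemma}\label{lemma:monodromy}
Analytic continuation multiplies every branch of $\lambda^{*}\sigma$
\begin{enumerate}[$(i)$]
\item by $\omega$, when $y_{i}$ makes a small loop around $y_{j}$;
\item by $-\omega^{2}$, when $y_{i}$ and $y_{j}$ are exchanged by a half twist;
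\item by $1$, when three points very close to each other are translated together along a loop in $E$ which avoids the other three.
\end{enumerate}
In $(ii)$, the form is viewed as a multivalued form on $M_{6}/\mathfrak{S}_{6}$.
\end{lemma}

\begin{proof}
In $(i)$, the bundle $L$ returns to itself, $u_{i}$ and $u_{j}$ are multiplied by $\omega^{-1}$, and the other coordinates are unchanged. The determinant is $\omega$. In $(ii)$, the line is changed by a transposition and by cube roots of unity. So the factor is minus a cube root of unity, and its square is $\omega$ by $(i)$.

For $(iii)$, write $y_{i}=y+\epsilon a_{i}$ for $i\leq3$, with $\sum a_{i}=0$, and take $y_{4},y_{5},y_{6}$ general. Then $L=L'(y)$, where $L'$ is a fixed cube root of $\rO(y_{4}+y_{5}+y_{6})$. So $L$ returns to itself, and the line is changed by a diagonal matrix $g$ of cube roots of unity. Take a basis of $H^{0}(L)$ made of a section not vanishing at $y$ and a section of $L'$. It shows that, as $\epsilon\to0$, the line tends to the line through two points
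\[(c_{1}:c_{2}:c_{3}:0:0:0)\quad\text{and}\quad(0:0:0:c_{4}:c_{5}:c_{6}).\]
Here $c_{i}^{-3}=\prod_{j\leq 3,\,j\neq i}(a_{i}-a_{j})$ for $i\leq3$, while $c_{4}^{3},c_{5}^{3},c_{6}^{3}$ are the residues attached to the section of $L'$. These numbers are non-zero and do not depend on $y$. Hence $g$ preserves the limit line, so it is scalar on each of the two blocks of three coordinates, and $\det g=1$.
\end{proof}

We shall not need a formula for $\lambda^{*}\sigma$, but only the image of $\lambda^{*}$ on covectors.

\begin{lemma}\label{lemma:differential}
The map $\lambda$ is dominant. There is a $4$-dimensional subspace $N_{L}\subset H^{0}(L^{3})$, depending only on $(E,L)$, such that at a general point
\[\lambda^{*}T^{*}F=h^{-1}N_{L}\,dz^{2}.\]
\end{lemma}

\begin{proof}
Use $|L|$ to write $E$ as $v^{2}=g(t)$, with $g$ of degree $4$, and take $dz=dt/v$. Then $h=R+Av$, where $R$ and $A$ are polynomials in $t$ of degrees $3$ and $1$. The coordinates $t_{j}$ of the $y_{j}$ are the roots of $P=R^{2}-A^{2}g$. Since $1/h=(R-Av)/P$, and $R=-Av$ at $y_{j}$, we find
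\[u_{j}(s)^{3}=-2\,\frac{A(t_{j})}{P'(t_{j})}\,s(t_{j})^{3}.\]
So, up to finitely many choices, the line is equivalent to the configuration in $\PP^{1}$ formed by the $t_{j}$ and the root of $A$. A general pair $(P,A)$ occurs, because $P$ is a square modulo $A^{2}$. Seven points on $\PP^{1}$ have four moduli, hence $\lambda$ is dominant.

The fiber of $\lambda$ is described by replacing $R$ with $R+A^{2}s$, for $s\in H^{0}(L)$, while $P$ and $A$ stay fixed. To first order, the $t_{j}$ do not move and $\delta g=2Rs$. A root $e$ of $g$ therefore moves by $\delta e=-2R(e)s(e)/g'(e)$. This tangent vector pairs with the quadratic differential $wh^{-1}dz^{2}$, $w\in H^{0}(L^{3})$, to give, up to a constant,
\[\sum_{e}\delta e\cdot\Res_{e}\frac{w\,dt}{h\,g}=\sum_{e}\delta e\cdot\frac{2\,w(e)}{R(e)g'(e)}=-4\sum_{e}\frac{s(e)\,w(e)}{g'(e)^{2}}.\]
The residues are taken on $E$, at the four ramification points. The right-hand side does not involve $h$. Its vanishing for all $s$ imposes two independent conditions on $w$, and these define $N_{L}$.
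\end{proof}

\begin{lemma}\label{lemma:sixth}
Let $D'$ be a divisor of degree $5$ on $E$, and let $0\neq f\in H^{0}(\rO(D'))$. For $L\in\Pic^{2}(E)$, define $y$ by $L^{3}\simeq\rO(D'+y)$, and view $f$ as a section of $L^{3}$. Then $f\notin N_{L}$ for all but finitely many $L$.
\end{lemma}

\begin{proof}
The condition $f\in N_{L}$ is closed in $L$. The sections which satisfy it for all $L$ form a subspace of $H^{0}(\rO(D'))$ of dimension $\leq4$. This subspace is stable under the theta group of $\rO(D')$, because $N_{L}$ is canonically attached to $(E,L)$. The theta group acts irreducibly on the $5$-dimensional space $H^{0}(\rO(D'))$, so the subspace is zero.
\end{proof}

\subsection{Eight points}
Denote the marked points on $M_{8}$ by $x_{1},\dots,x_{4},p_{1},p_{2},q_{1},q_{2}$, and put $x=\sum x_{i}$. We apply the above construction to the three divisors
\[D_{1}=x+p_{1}+q_{1},\qquad D_{2}=x+p_{2}+q_{2},\qquad D_{3}=x+q_{1}+q_{2}.\]
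Choosing branches, we get germs of maps $\lambda_{k}\colon M_{8}\to F$. Set $\sigma_{k}=\lambda_{k}^{*}\sigma$ and $N_{k}=\lambda_{k}^{*}T^{*}F$. At a general point, $\sigma_{k}\in\bigwedge^{2}N_{k}$ has rank $4$.

\begin{prop}\label{prop:nonzero}
The $6$-form $\sigma_{1}\wedge\sigma_{2}\wedge\sigma_{3}$ is non-zero.
\end{prop}

\begin{proof}
For $k=1,2$, let $\partial_{k}$ be the vector which moves $p_{k}$ alone, and let $\alpha_{k}$ be the contraction of $\sigma_{k}$ with $\partial_{k}$. It belongs to $N_{k}$, and it kills $\partial_{k}$, so it lies in $H^{0}(\rO(x+q_{k}))\,dz^{2}$. By Lemma \ref{lemma:differential}, at a general point some element of $N_{k}$ has a pole at $p_{k}$. Hence $d\lambda_{k}(\partial_{k})\neq0$ and $\alpha_{k}\neq0$. Contracting our form with $\partial_{1}$ and $\partial_{2}$ gives $\pm\,\alpha_{1}\wedge\alpha_{2}\wedge\sigma_{3}$.

The covector $\alpha_{1}$ depends neither on $p_{2}$ nor on $q_{2}$. Moving $q_{2}$, we deduce from Lemma \ref{lemma:sixth} with $D'=x+q_{1}$ that $\alpha_{1}\notin N_{3}$ in general. Next, $\alpha_{2}$ is in general not a multiple of $\alpha_{1}$. This is clear if $\alpha_{1}\notin H^{0}(\rO(x+q_{2}))\,dz^{2}$. Otherwise we move $p_{2}$, and Lemma \ref{lemma:sixth} with $D'=x+q_{2}$ gives $\alpha_{1}\notin N_{2}$.

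So, modulo $\alpha_{1}$, the form $\sigma_{3}$ still has rank $4$ and $\alpha_{2}$ is non-zero. The product of a $2$-form of rank $4$ with a non-zero covector is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theta}]
Let $\mathbb{L}$ be the local system of $K$-vector spaces on $M_{8}$ spanned by the branches of $\sigma_{1}\wedge\sigma_{2}\wedge\sigma_{3}$. It is non-zero, and its monodromy group is a finite $3$-group. Forgetting the $x_{i}$ defines a map $M_{8}\to M_{4}$. Its fiber is the configuration space of four points on $U=E\setminus\{p_{1},p_{2},q_{1},q_{2}\}$.

By Lemma \ref{lemma:monodromy}$(ii)$, a half twist of two of the $x_{i}$ acts on $\mathbb{L}$ by $(-\omega^{2})^{3}=-1$. The braid group of $U$ therefore acts through $\pi_{1}(U)^{4}\rtimes\mathfrak{S}_{4}$, with $\mathfrak{S}_{4}$ acting by the sign. So the four copies of $\pi_{1}(U)$ act in the same way. Since they commute with each other, their common image is abelian. It has exponent $3$, by Lemma \ref{lemma:monodromy}$(iii)$. Thus, along a fiber, $\mathbb{L}$ is a sum of characters $\chi^{\boxtimes4}$ with $\chi^{3}=1$. Fix a $\chi$ which occurs. By Lemma \ref{lemma:monodromy}$(i)$, its local monodromy is $\omega$ at $p_{1},p_{2}$ and $\omega^{2}$ at $q_{1},q_{2}$.

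Let $C\to E$ be the cyclic triple cover defined by $\chi$. The characters of order $3$ with these local monodromies form a torsor under $H^{1}(E,\Z/3)$. Hence there is a connected variety $B$,
\begin{equation}\label{eq:tower}
\text{a tower of $\Z/3$-covers of a dense open subset of $M_{4}$,}
\end{equation}
over which the curves $C$ form a family $\rC\to B$, and such that the $\chi^{\boxtimes4}$-part of $\mathbb{L}$ becomes constant on a dense open subset of $\rC^{4/B}$. Let $\tilde\phi\neq0$ be a section of this part.

On a finite cover, $\tilde\phi$ is a $K$-linear combination of pull-backs of $\sigma^{\boxtimes3}$ under rational maps to $F^{3}$. So $\tilde\phi$ extends holomorphically to any smooth compactification of $\rC^{4/B}$, and it is the image of a generator of $H^{6,0}(E_{0}^{6})$ under a correspondence $\Theta$ of degree $0$. In particular its cohomology class is non-zero on every dense open subset.

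The form $\tilde\phi$ is skew under $\mathfrak{S}_{4}$, and the four groups of deck transformations act on it by the same non-trivial character. Let $W\subset H^{1}(C,K)$ be the eigenspace for this character. It has dimension $4$, as $U$ has Euler characteristic $-4$. The character does not occur in $H^{0}(C)$ or $H^{2}(C)$. So $\tilde\phi$ is a closed section
\[\phi\in H^{0}(B,\Omega^{2}_{B}\otimes\Sym^{4}W^{1,0}),\]
and its class lies in $H^{2}(B,\Sym^{4}W)$.

It remains to see that the Prym varieties of $C\to E$ form a Weil family, once $B$ is shrunk and replaced with a finite \'etale cover. We have $W^{1,0}=H^{0}(M')$ and $\overline W{}^{1,0}=H^{0}(M'')$, where, up to order,
\[M'^{3}\simeq\rO(p_{1}+p_{2}+2q_{1}+2q_{2}),\qquad M'\otimes M''\simeq\rO(p_{1}+p_{2}+q_{1}+q_{2}).\]
Both bundles have degree $2$, and in general they are not isomorphic. The codifferential of the period map is the multiplication $H^{0}(M')\otimes H^{0}(M'')\to H^{0}(M'\otimes M'')$. It is bijective by the base-point-free pencil trick, so the period map is generically \'etale.

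Finally, we compute the intersection form on $W$, viewed as the homology of $U$ with coefficients in a local system of rank one. Choose simple closed curves $a,b$ in $U$ which meet once. Pushing $p_{1}$ along them, we can arrange that $\chi(a)=\chi(b)=1$. In the disc complementary to $a\cup b$, take simple closed curves $c$ around $\{p_{1},q_{1}\}$ and $c'$ around $\{q_{1},p_{2}\}$, meeting twice. Then $\chi(c)=\chi(c')=1$, and the four curves define isotropic vectors of $W$. Up to roots of unity, $\langle a,b\rangle=1$ and $\langle c,c'\rangle=1-\omega$, and the two pairs are orthogonal to each other. So $W$ is a sum of two hyperbolic planes, and we identify it with $W_{0}$.
\end{proof}

\subsection{The level}
By Proposition \ref{prop:removable}, the form $\phi$ just constructed comes from a form $\phi_{\rD}$ on $\rD$. A level structure on $H^{2}$ only sees the quotient $G/\{\pm1\}$, so we need to control the signs at every prime.

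\begin{prop}\label{prop:level}
There is a compact open subgroup $\rK\subset G(\Af)$ containing $\prod_{r}\{\pm1\}$, the product being over all primes $r$, such that $\phi_{\rD}$ is invariant under $G(\Q)\cap\rK$.
\end{prop}

\begin{proof}
Take $B$ as in \eqref{eq:tower}. Let $\Gamma_{\phi}\subset G(\Q)$ be generated by $-1$ and by the monodromy operators of $B$ of determinant $1$. It is an arithmetic group. It fixes $\phi_{\rD}$, because $-1$ acts trivially on $\rD$ and on $\Sym^{4}W_{0}$. The group $G$ is simply connected of $\Q$-rank $2$, so it has the congruence subgroup property \cite{Raghunathan}, \cite{PR}. By strong approximation, the closure $\rK$ of $\Gamma_{\phi}$ in $G(\Af)$ is therefore open, and $\Gamma_{\phi}=G(\Q)\cap\rK$.

By the Picard--Lefschetz formula, the Dehn twists along $a,b,c,c'$ act on $W$ as the transvections along these vectors, up to deck transformations. They lie in a $\Q$-subgroup $\SL_{2}\times\SL_{2}$ of $G$, with one factor for each hyperbolic plane. In suitable bases, they are upper and lower elementary matrices with entries $\pm1$ or $\pm|1-\omega|^{2}=\pm3$. By \eqref{eq:tower}, their $3^{m}$-th powers lie in $\Gamma_{\phi}$ for some $m$. Hence $\rK$ contains $\prod_{r\neq3}\SL_{2}(\Z_{r})^{2}$, and in particular $\prod_{r\neq3}\{\pm1\}$. It also contains $-1\in G(\Q)$, which takes care of the prime $3$.
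\end{proof}

\section{The fifth power of the Fermat cubic curve}\label{sect:AJ}

In this section we prove Theorem \ref{thm:AJ}, by specializing a family of cycles over a modular curve at a CM point.

Let $\rE\to Y(3)$ be the smooth part of the Hesse pencil, that is, the universal elliptic curve of level $3$. Let $(a_{ij})$ be a $3\times3$ matrix whose rows are points of $E_{0}$. The two triples
\begin{gather*}
(a_{11}a_{22}a_{33},\ a_{12}a_{23}a_{31},\ a_{13}a_{21}a_{32}),\\
(a_{11}a_{23}a_{32},\ a_{12}a_{21}a_{33},\ a_{13}a_{22}a_{31})
\end{gather*}
have the same product. They also have the same sum of cubes, since $\det(a_{ij}^{3})=0$. So they lie on the same member of the pencil, and we get a rational map (\emph{cf.}~\cite{Schoen87})
\begin{equation}\label{eq:Schoen}
E_{0}^{3}\dashrightarrow\rE\times_{Y(3)}\rE.
\end{equation}
It is dominant. Indeed, two general points of a member can be scaled to have the same product. They then come from a matrix with $\det(a_{ij}^{3})=0$, and rescaling the columns puts the rows on $E_{0}$.

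Let $H$ be the first cohomology of $\rE/Y(3)$, and let $\mathbb{V}=\psi^{3}\otimes\Sym^{2}H(3)$. Project the graph of \eqref{eq:Schoen} onto the relative motive with realization $\psi^{3}\otimes\Sym^{2}H$. This gives a family of homologically trivial cycles $\xi_{y}\in\CH^{3}(E_{0}^{3}\times\rE_{y}^{2})_{K}$, defined over a number field $k_{0}\supset K$. The class of the family is an element
\[c\in H^{1}(Y(3)_{k_{0}},\mathbb{V}),\qquad\text{with}\quad y^{*}c=\AJ(\xi_{y}).\]
The cusp form $\eta^{8}\in S_{4}(\Gamma(3))$ defines a holomorphic $3$-form, whose pull-back under \eqref{eq:Schoen} is non-zero. Hence \emph{$c$ is non-zero on $Y(3)_{\overline\Q}$}. There it restricts to zero on the inertia groups at the cusps, for reasons of weight.

We use the following theorem of Ihara \cite{Ihara}. Let $N\geq3$, and let $r\equiv-1\pmod N$ be a prime. Then the supersingular points of the geometrically connected modular curve $X(N)$ over $\F_{r^{2}}$ are rational, and a finite \'etale cover of $X(N)$ in which they all split completely is trivial.

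\begin{proof}[Proof of Theorem \ref{thm:AJ}]
Call $y\in Y(3)(\overline\Q)$ \emph{admissible} if $\End(\rE_{y})$ is an order of $K$ of conductor prime to $7$. There is then an isogeny $E_{0}\to\rE_{y}$ of degree prime to $7$. Let $\mathbb{T}\subset\mathbb{V}$ be the natural $\Z_{7}$-lattice. The decomposition $H_{y}=\psi\oplus\overline\psi$ splits off a summand $\mathbb{T}'_{y}$ of $\mathbb{T}_{y}$ of rank one, corresponding to $\psi^{5}(3)$. If the component of $y^{*}c$ in $\mathbb{T}'_{y}\otimes\Q$ is non-zero, we obtain $\zeta$ by transporting $\xi_{y}$ to $E_{0}^{5}$ and projecting onto $\psi^{5}$. So we assume that this component vanishes for all admissible $y$, and we derive a contradiction.

After scaling, $c$ is represented by a cocycle with values in $\mathbb{T}$, which is a coboundary in $\mathbb{T}$ on the inertia groups at the cusps.

\emph{Step 1: bounded torsion.} Let $k'$ be obtained from $k_{0}$ by adjoining the prime-to-$7$ torsion of $E_{0}$. It is unramified over $k_{0}$ at the primes above $7$. Every admissible $y$ is defined over $k'$, and over $k'$ the module $\mathbb{T}'_{y}$ is a lattice in $\psi^{5}(3)$. Inertia at $7$ acts on $\psi^{5}(3)$ through an infinite group, because the Hodge--Tate weight is non-zero. Now the torsion of $H^{1}(k_{0}(y),\mathbb{T}'_{y})$ is a quotient of $H^{0}(k_{0}(y),\mathbb{T}'_{y}\otimes\Q/\Z)$. It is therefore killed by a power of $7$ which does not depend on $y$. After scaling $c$ again, \emph{the component of $y^{*}c$ in $H^{1}(k_{0}(y),\mathbb{T}'_{y})$ is zero for all admissible $y$}.

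\emph{Step 2: reduction modulo $7^{m}$.} Fix $m\geq1$ and put $N=3\cdot7^{m}$. Let $k_{1}\supset k_{0}(\mu_{N},E_{0}[7^{m}])$ be a finite Galois extension of $\Q$. On $Y(N)_{k_{1}}$ the sheaf $\mathbb{T}/7^{m}$ is constant, and $c$ gives a homomorphism which is trivial on the inertia groups at the cusps:
\[\rho\colon\pi_{1}(X(N)_{k_{1}})\to\mathbb{T}/7^{m}.\]
Choose a large prime $r$ whose Frobenius in $k_{1}$ is complex conjugation. Then $r\equiv-1\pmod N$, the prime $r$ is inert in $K$, and the residue fields of $k_{1}$ above $r$ are $\F_{r^{2}}$. The cover defined by $\rho$ has good \'etale reduction at such a place.

Let $s\in X(N)(\F_{r^{2}})$ be supersingular. The Frobenius endomorphism of $\rE_{s}$ is $-r$, so all endomorphisms of $\rE_{s}$ are defined over $\F_{r^{2}}$. The field $K$ embeds in the quaternion algebra $\End(\rE_{s})\otimes\Q$, whose unit group is dense in $\GL_{2}(\Q_{7})$. We can thus find three embeddings whose six eigenlines in $H_{s}$ are pairwise distinct modulo $7$. For each of them, the order $K\cap\End(\rE_{s})$ is maximal at $7$. The curve $\rE_{s}$, with its level structure and the action of this order, lifts to the Witt vectors of $\F_{r^{2}}$ (Deuring's theorem; see \cite{Gross}). The lift lies over an admissible point $y$. By Step 1, the $\mathbb{T}'_{y}$-component of $\rho(\Frob_{s})$ is zero.

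So $\rho(\Frob_{s})$ is a binary quadratic form over $\Z/7^{m}$ which vanishes in three directions that are distinct modulo $7$. Hence $\rho(\Frob_{s})=0$ for every supersingular $s$. By Ihara's theorem the cover is trivial modulo $r$, and therefore $\rho$ is trivial on the geometric fundamental group of $X(N)$.

\emph{Step 3.} As $m$ is arbitrary, $c$ vanishes on the kernel of $\pi_{1}(Y(3)_{\overline\Q})\to\SL_{2}(\Z_{7})$. Its geometric class thus comes from $H^{1}(\SL_{2}(\Z_{7}),\Sym^{2}\Q_{7}^{2})$. This group is zero, because $\mathfrak{sl}_{2}$ is semisimple. We have reached a contradiction.
\end{proof}

\section{Hyper-K\"ahler varieties of generalized Kummer type}\label{sect:Kummer}

In this section we carry the cycles of Proposition \ref{prop:survive} over to the universal hyper-K\"ahler variety, and prove Theorem \ref{thm:main}.

Let $(X,h)$ be a member of $\rF$. The translations by $(n+1)$-torsion points of a generalized Kummer variety $K_{n}(A)$ deform to $X$. Let $H^{*}(X)^{\inv}$ be the subalgebra of $H^{*}(X,\Q)$ which they fix. Poincar\'e duality is non-degenerate on it. We need the following known facts.

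\begin{enumerate}[(a)]
\item The intermediate Jacobian $J^{3}(X)$ is an abelian fourfold of Weil type of discriminant $1$, for the field $\Q(\sqrt{-d(n+1)})=K$. As $X$ varies, these fourfolds form a complete family (\cite{OG21}, \cite[Proposition 1.7]{Markman}). We identify $H^{3}(X,K)$ with $W_{0}\oplus\overline{W}_{0}$, the group $\Spin(h^{\perp})$ with $G$, and the period domain of $\rF$ with $\rD$.

\item The monodromy operators of determinant $1$ on $H^{2}(X)$ act on $H^{*}(X)^{\inv}$ through an algebraic representation of $\Spin(H^{2}(X,\Q))$ (\cite[Theorems 1.2 and 1.4]{Markman}). This is the Looijenga--Lunts--Verbitsky representation \cite{LL}, so it induces the Hodge structures.

\item There is an abelian fourfold $J$ isogenous to $J^{3}(X)$, and a finite \'etale quotient $M$ of $X\times J$, such that $(X,J,M)$ is a deformation of
\[(K_{n}(A),\ A\times\hat A,\ A^{[n+1]}\times\hat A).\]
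The last variety is a moduli space of sheaves on $A$. The relative $\mathcal{E}xt^{1}$ sheaf $\mathcal{G}$ on its square deforms, as a twisted reflexive sheaf, to $M\times M$ (\cite[\S1.4]{Markman}). In particular the parallel transport of
\[\kappa(\mathcal{G})=\mathrm{ch}(\mathcal{G})\exp(-c_{1}(\mathcal{G})/\mathrm{rk}\,\mathcal{G})\]
is algebraic on $M\times M$.
\end{enumerate}

\begin{lemma}\label{lemma:occurs}
For $n\geq14$, the representation $\Sym^{4}W_{0}$ of $G$ occurs in $H^{2n-4}(X)^{\inv}\otimes K$.
\end{lemma}

\begin{proof}
Over $\C$, the group $G$ is conjugate in $\Spin(H^{2})$ to the stabilizer of the class of the Hilbert--Chow divisor of $K_{n}(A)$. This stabilizer is $\SL(H^{1}(A))$, acting through the monodromy of complex tori. Consider the partition $(1,2,3,4,n-9)$ of $n+1$, whose five parts are distinct. Its stratum in $K_{n}(A)$ contributes a direct summand $H^{*-2(n-4)}(A^{4})$ to $H^{*}(K_{n}(A))^{\inv}$ \cite{GS}. In degree $2n-4$, this summand contains $H^{1}(A)^{\otimes4}$, hence $\Sym^{4}H^{1}(A)$. So one of $\Sym^{4}W_{0}$ and $\Sym^{4}\overline W_{0}$ occurs. Both do, since the cohomology is defined over $\Q$.
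\end{proof}

By (b), we obtain morphisms of Hodge structures with coefficients in $K$
\[\iota\colon V(4-n)\to H^{2n-4}(X)^{\inv},\qquad\iota'\colon H^{2n-4}(X)^{\inv}\to V(4-n),\]
which are $G$-equivariant and satisfy $\iota'\circ\iota=\mathrm{id}$.

The next lemma is a small part of the Hodge conjecture for varieties of Kummer type, recently treated in \cite{FF} and \cite{WW}. We give a direct proof; the use of $\mathcal{G}$ for such purposes goes back to \cite{Markman} and \cite{Foster}.

\begin{lemma}\label{lemma:algebraic}
For $X$ very general in $\rF$, the morphisms $\iota$ and $\iota'$ are induced by algebraic correspondences between $J^{4}$ and $X$.
\end{lemma}

\begin{proof}
Pull $\kappa(\mathcal{G})$ back to $X\times J$, using $X\to M$ on the first factor and $J\to M$ on the second. Let $I\subset H^{*}(X)^{\inv}$ be the sum of the images of $H^{*}(J)$ under the homogeneous components of this algebraic class. We claim that $I$ and $h$ generate $H^{*}(X)^{\inv}$.

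Compute first on $K_{n}(A)$. Let $\mathcal{I}$ be the universal ideal sheaf on $K_{n}(A)\times A$, and let $\mathcal{I}'$ be the family of sheaves on $A$ parameterized by $A\times\hat A$. Up to a multiple of the class of a point, the pull-back of $\mathrm{ch}(\mathcal{G})$ is
\[-\int_{A}\mathrm{ch}(\mathcal{I})^{\vee}\,\mathrm{ch}(\mathcal{I}').\]
The map $H^{*}(A)\to H^{*}(A\times\hat A)$ given by $\mathrm{ch}(\mathcal{I}')$ is injective: after restriction to $\hat A$, it is multiplication by an invertible class followed by the Fourier transform. So all K\"unneth components of $\mathrm{ch}(\mathcal{I})$ appear, modulo the class of a point. They generate the image of $H^{*}(A^{[n+1]})$ \cite{LQW}, which is $H^{*}(K_{n}(A))^{\inv}$. Moreover, the pull-backs of $\mathrm{ch}(\mathcal{G})$ and $\kappa(\mathcal{G})$ differ by a factor $e^{\alpha}e^{\beta}$, with $\alpha\in H^{2}(K_{n}(A))$ and $\beta\in H^{2}(A\times\hat A)$.

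It follows that $I$ and $H^{2}$ generate the invariant algebra, and that $I\cap H^{2}$ has codimension $\leq1$ in $H^{2}$. Both statements persist under parallel transport to $X$. There $I\cap H^{2}$ is a Hodge substructure and $h^{\perp}$ is irreducible, so $I\supset h^{\perp}$. This proves the claim.

Thus $H^{*}(X)^{\inv}$ is spanned by images of algebraic correspondences from powers of $J$. By semisimplicity, $\iota$ and the transpose of $\iota'$ lift to morphisms of Hodge structures with values in the cohomology of these powers. The Hodge group of $J$ is $G$. By the invariant theory of $\SL_{4}$, the Hodge classes on powers of $J$ are generated by divisors and pull-backs of Weil classes. The latter are algebraic (\cite{Schoen88}, \cite[Theorem 1.5]{Markman}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\rK$ be the group of Proposition \ref{prop:level}. By (b), for $\ell\geq3$ the monodromy of $\rF_{\ell}$ on $H^{*}(X)^{\inv}$ is given by elements of $G(\Q)$ which preserve $H^{2}(X,\Z)$ and act trivially on it modulo $\ell$. The kernel of $G\to\SO(h^{\perp})$ is $\{\pm1\}$. So the elements of $G(\Af)$ with these two properties form compact groups whose intersection, over all $\ell$, is $\prod_{r}\{\pm1\}$. Since $\rK$ is open and contains this product, we can choose $\ell$ such that the monodromy of $\rF_{\ell}$ lies in $\rK$. Then $\phi_{\rD}$ descends to $\rF_{\ell}$. Writing $f\colon\rX\to\rF_{\ell}$ for the universal family, we get a class
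\begin{equation}\label{eq:class}
\iota[\phi_{\rD}]\in H^{2}(\rF_{\ell},R^{2n-4}f_{*}\C).
\end{equation}

The base constructed in \S\ref{sect:lines} and the stack $\rF_{\ell}$ are both generically finite over arithmetic quotients of $\rD$. We may therefore replace $B$ with a variety which is \'etale over both, in such a way that the two variations $W$ agree. After shrinking $B$ and passing to a finite \'etale cover, we may assume two more things. First, the cycles of Lemma \ref{lemma:algebraic} spread to relative correspondences
\[\Psi\colon\rV\to\rX_{B},\qquad\Psi'\colon\rX_{B}\to\rV\]
of degrees $n-4$ and $4-n$, inducing $\iota$ and $\iota'$. Second, $B$ is a Galois cover of a dense open substack of $\rF_{\ell}$, with finite group $\Pi$.

The group $\Pi$ acts on $\rX_{B}$, and
\[\Xi=\sum_{g\in\Pi}g^{*}\circ\Psi\circ\Theta\]
is a $\Pi$-invariant correspondence from $E_{0}^{6}$ to $\rX_{B}$. It descends over the open substack, and extends to a correspondence from $E_{0}^{6}$ to $\rX$, still denoted by $\Xi$. Set
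\[z_{t}=\Xi_{*}(\zeta\times\langle t\rangle)\in\CH^{n}(\rX)_{K},\qquad t\in E_{0}(\C).\]
These cycles are algebraically trivial, and they depend additively on $t$.

Let $v$ be the generator of $H^{6,0}(E_{0}^{6})$ with $\Theta_{*}v=[\phi]$. The class $\Psi_{*}\Theta_{*}v$ lies in the second step of the Leray filtration of $\rX_{B}\to B$. Its graded part is the pull-back of \eqref{eq:class}, so it is $\Pi$-invariant. Consequently
\[(\Psi'\circ\Xi)_{*}v=|\Pi|\cdot[\phi]\neq0\quad\text{in }H^{2}(B,V)\otimes_{K}\C.\]
Proposition \ref{prop:survive} thus applies to $\Psi'\circ\Xi$. It shows that $\Psi'_{*}z_{t}$, and \emph{a fortiori} $z_{t}$, is non-zero on the generic fiber for all $t$ outside a countable subgroup of $E_{0}(\C)$.

The restrictions of the $z_{t}$ to the geometric generic fiber therefore form an uncountable set, and so they span a $K$-vector space of uncountable dimension. Writing $z_{t}=z_{t}'+\omega z_{t}''$, with $z'_{t}$ and $z''_{t}$ rational and algebraically trivial, we obtain $(ii)$. Statement $(i)$ follows, since a cycle which is non-zero on the generic fiber is non-zero on a very general one.
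\end{proof}

\end{document}
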